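\documentclass[12pt]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amssymb,mathrsfs,hyperref}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\KK}{\mathbb K}
\newcommand{\bF}{\mathbf F}
\newcommand{\Alt}{\mathfrak A}
\newcommand{\Sym}{\mathfrak S}
\newcommand{\mm}{\mathfrak m}
\newcommand{\OOO}{\mathscr O}
\newcommand{\mumu}{\boldsymbol\mu}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\disc}{\operatorname{disc}}
\renewcommand\labelenumi{\rm(\roman{enumi})}

\numberwithin{equation}{subsection}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{stheorem}[equation]{Theorem}
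\newtheorem{slemma}[equation]{Lemma}
\newtheorem{sproposition}[equation]{Proposition}
\newtheorem{scorollary}[equation]{Corollary}
\newtheorem{sclaim}[equation]{Claim}
\theoremstyle{definition}
\newtheorem{notation}[subsection]{Notation}
\newtheorem{sremark}[equation]{Remark}

\begin{document}

\title{Finite quotients of the projective three-space are rational}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the quotient of $\PP^3$ by an arbitrary finite group of projective transformations is rational. Consequently, every finite subgroup of $\GL_4(\CC)$ has a purely transcendental field of invariants.
\end{abstract}

\maketitle

\section{Introduction}

Let a finite group $G$ act linearly on a complex vector space $V$. Noether's problem, in its linear form, asks whether $V/G$ is rational. Since $V/G$ is birational to $\PP(V)/G\times\PP^1$, the theorems of L\"uroth and Castelnuovo give a positive answer for $\dim V\le3$, cf.\ \cite[Ch.~17]{Bur}. In large dimension the answer can be negative \cite{Sal}.

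This paper is about the first dimension in which no general theorem applies, namely $\dim V=4$. The main difficulty comes from the primitive groups. Their classification can be arranged as follows.

\begin{theorem}[{\cite{Bli}}]\label{thm:Bli}
A finite primitive subgroup of $\PGL_4(\CC)$ is conjugate to one of the following:
\begin{enumerate}
\item $\Alt_5$ or $\Sym_5$ \textup(two classes each\textup), $\operatorname{PSp}_4(\bF_3)$, $\Alt_4\times\Alt_5$, $\Alt_5\times\Alt_5$, $\Alt_5\wr\mumu_2$;
\item $\Alt_7$, $\Alt_6$, $\Sym_6$, $\PSL_2(\bF_7)$, $\Sym_4\times\Alt_5$;
\item an extension $\mumu_2^4.H$ with $H\subset\Sym_6$, where $\mumu_2^4$ is the image of the Heisenberg group.
\end{enumerate}
\end{theorem}

The quotients by the groups in (i) are known to be rational \cite{Mae}, \cite{P10}, \cite{P24}. Prokhorov's survey \cite{P10} and its sequel \cite{P24} leave open the groups
\[
\Alt_7,\qquad \Alt_6,\qquad \Sym_6,\qquad \mumu_2^4.\Alt_6,\qquad \mumu_2^4.\Alt_5\ \text{(one of two classes)},\qquad \Sym_4\times\Alt_5 .
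\]
For the last group rationality is asserted by Karzhemanov \cite{Kar}, while \cite{P24} records only stable rationality. We give an independent proof for that group, settle the other five, and obtain the following result.

\begin{theorem}\label{thm:main}
For every finite subgroup $G\subset\PGL_4(\CC)$ the variety $\PP^3/G$ is rational.
\end{theorem}

\begin{corollary}\label{cor:main}
For every finite subgroup $G\subset\GL_4(\CC)$ the field $\CC(x_1,\dots,x_4)^G$ is purely transcendental over $\CC$. Noether's problem over $\CC$ has a positive answer for every finite group with a faithful representation of dimension at most four, in particular for the double covers of $\Alt_6$ and $\Alt_7$.
\end{corollary}

For the groups in (ii) and (iii) the space $\PP^3$ is $G$-birationally rigid \cite{CS}, so there is no equivariant Mori fibration to work with. We look for a pencil on the quotient instead. In most cases its generic member is birational to a quartic del Pezzo surface over $\CC(\lambda)$. Such a surface need not be rational. Ours are, because a singular curve of the quotient turns out to be a section of the pencil.

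In Section~\ref{sect:A7} we treat $\Alt_7$, by restricting the invariants of the Weyl group of $E_8$. Sections~\ref{sect:A6} and~\ref{sect:L27} deal with $\Alt_6$, $\Sym_6$ and $\PSL_2(\bF_7)$. The groups in (iii) lead to quotients of the Segre cubic (Section~\ref{sect:Segre}), and $\Sym_4\times\Alt_5$ leads to the Mukai--Umemura threefold (Section~\ref{sect:MU}). The proof is assembled in Section~\ref{sect:proof}. The group $\PSL_2(\bF_7)$ and the solvable imprimitive groups are also discussed in \cite{P10}. We include proofs for them for completeness and claim no priority.

Noether's problem for the permutation representations of the alternating groups was recently solved by Scavia, Tschinkel and Zhang \cite{STZ}, after work of Scavia on $\Alt_6$ and $\Alt_7$ \cite{Sca}. Those results do not cover the double covers, and we do not use them. Section~\ref{sect:Segre} is close in spirit to the analysis of a discriminant double cover in \cite{Sca}.

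\section{Preliminaries}

\begin{notation}
The ground field is $\CC$ unless stated otherwise. The symbols $\mumu_n$, $\Sym_n$, $\Alt_n$ stand for the cyclic, symmetric and alternating groups, $\tilde\Alt_n$ is the non-split double cover of $\Alt_n$, and $\omega=e^{2\pi i/3}$.

When a group $G\subset\SL(V)$ containing $-1$ is fixed, $R_n$ is the space of $G$-invariant forms of degree $2n$, and $h(n)=\dim R_n$. The values of $h$ that we need are listed in the appendix.

Throughout, $\KK$ is the function field of a unirational threefold, and $\Bbbk=\CC(\lambda)$ for a non-constant $\lambda\in\KK$.
\end{notation}

\subsection{Surfaces over $\Bbbk$}
By Castelnuovo's theorem, $\KK$ is rational if it is purely transcendental over a subfield of transcendence degree $2$. By Tsen's theorem, conics and quadrics over $\Bbbk$ have rational points.

\begin{stheorem}[{see \cite{Isk}}]\label{thm:Isk}
A smooth projective geometrically rational surface $Z$ over $\Bbbk$ with $K_Z^2\ge5$ is $\Bbbk$-rational. In particular, so is a conic bundle over $\PP^1_\Bbbk$ with at most three degenerate geometric fibers.
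\end{stheorem}

\begin{slemma}[cf.\ \cite{CT}]\label{lem:quartic}
Let $\KK=\Bbbk(Z)$, where the surface $Z\subset\PP^4_\Bbbk$ is an irreducible component of the intersection of two quadrics, or of a hyperplane and a cubic. If $Z$ has a singular $\Bbbk$-point, then $\KK$ is rational.
\end{slemma}

\begin{proof}
The algebraic closure of $\Bbbk$ in $\KK$ is a rational function field by L\"uroth's theorem. If it is larger than $\Bbbk$, then over this field $Z$ splits into planes or quadrics, and we are done. So assume that $Z$ is geometrically integral, and project from the singular point. If $Z$ is a cone with this vertex, then Castelnuovo's theorem applies. Otherwise the projection has finite degree $\delta$, and its image $Z'$ satisfies $\delta\deg Z'\le\deg Z-2$. Either $\deg Z\le3$, or $\deg Z=4$ and $Z$ spans $\PP^4$, in which case $\deg Z'\ge2$. Hence $\delta=1$ and $Z'$ is a plane or a quadric.
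\end{proof}

The following criterion needs no equations.

\begin{sproposition}\label{prop:crit}
Let $\KK=\Bbbk(\Sigma)$, where $\Sigma$ is a smooth projective surface over $\Bbbk$. Let $D$ and $\Theta$ be disjoint curves on $\Sigma$ defined over $\Bbbk$. Assume that
\begin{enumerate}
\item the intersection form on the geometric components of $D$ is negative definite;
\item $\Theta$ is a non-empty geometrically connected union of $(-2)$-curves;
\item $h^0(\Sigma\setminus D,-K_\Sigma)\ge5$.
\end{enumerate}
Then $\KK$ is rational.
\end{sproposition}

\begin{proof}
Choose five independent sections as in (iii), and let $\Pi$ be the smallest effective divisor bounding their poles. Suppose that $\Pi\ne0$. By (i), some geometric component $C$ of $\Pi$ has $\Pi\cdot C<0$. By minimality of $\Pi$ we have $(\Pi-K_\Sigma)\cdot C\ge0$, so $C$ is a $(-1)$-curve. Its Galois conjugates are disjoint by (i). Contracting them preserves all the assumptions. Thus we may assume that $h^0(\Sigma,-K_\Sigma)\ge5$.

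Let $\Sigma\to Z$ be a minimal model over $\Bbbk$. Then $h^0(-K_Z)\ge5$, and $Z$ is a del Pezzo surface or a relatively minimal conic bundle $\pi\colon Z\to B$. If $\pi$ has a section, we are done by Castelnuovo's theorem. So we assume that it has none. We claim that $|-K_Z|$ is free and $h^0(-K_Z)=K_Z^2+1$. This is clear for del Pezzo surfaces.

Suppose that $B$ has positive genus. A member of $|-K_Z|$ is the sum of an integral bisection $C$ and of $a\ge0$ geometric fibers. Then $-2a=\deg\omega_C\ge2\deg\omega_B\ge0$, so $a=0$. Now $C^2=K_Z^2\le0$ gives $h^0(-K_Z)\le1+h^0(\OOO_C)\le3$, a contradiction.

Hence $B\simeq\PP^1$. Write $\pi_*\OOO(-K_Z)=\bigoplus\OOO(a_i)$ with $a_1\le a_2\le a_3$. Then $Z$ is given in the corresponding scroll by a quadratic form in which $x_i^2$ has a coefficient of degree $2a_i+2-\sum a_j$, and $K_Z^2=2+\sum a_j$. As $\pi$ has no section, these coefficients are non-zero, so $a_2+a_3\le a_1+2$. If $a_1<0$, this gives $h^0(-K_Z)\le3$. Therefore $a_1\ge0$, which proves the claim.

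If $K_Z^2\ge5$, apply Theorem~\ref{thm:Isk}. Otherwise $h^0(-K_Z)=5$ and $K_Z^2=4$. Blowing up any point of $Z$ decreases $h^0(-K)$, so $\Sigma=Z$. The anticanonical model of $Z$ is an intersection of two quadrics, and the image of $\Theta$ is a singular $\Bbbk$-point on it. Apply Lemma~\ref{lem:quartic}.
\end{proof}

\subsection{Conic bundles}
The next lemma is a mild abstraction of the arguments in \cite[\S2]{P24}.

\begin{slemma}\label{lem:pencil}
Let $X\to S$ be a rational curve fibration over a projective surface with quotient singularities, smooth outside a curve $D$ and finitely many points. Suppose that $S$ has a pencil of rational curves such that $D$ has at most one analytic branch at each base point, and a general member meets $D$ in at most three other points. Then $X$ is rational.
\end{slemma}

\begin{proof}
By \cite{Sar}, $X$ is birational to a standard conic bundle over a log resolution of $(S,D)$ on which the pencil is free. A smooth rational component of the discriminant meets the rest of the discriminant in at least two points \cite[\S2]{P24}. The curves over a base point form a tree of smooth rational curves, which meets the proper transform of $D$ at most once. So none of them lies in the discriminant, and Theorem~\ref{thm:Isk} applies.
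\end{proof}

Let $Q=\{x_1^2+x_2^2+x_3^2=z^2\}\simeq\PP^1\times\PP^1$. Let $\Sym_4$ act on $(x_1,x_2,x_3)$ by rotations of the cube, and let $\tau$ change the sign of $z$. Put $\Sym_4'=\Alt_4\cup\tau(\Sym_4\setminus\Alt_4)$.

\begin{scorollary}\label{cor:oct}
Let $H$ be $\Sym_4\times\langle\tau\rangle$, $\Alt_4\times\langle\tau\rangle$ or $\Sym_4'$. If a rational curve fibration over $Q/H$ is smooth outside the branch locus of $Q\to Q/H$, then its total space is rational.
\end{scorollary}

\begin{proof}
Let $e_1=z^2,e_2,e_3$ be the elementary symmetric functions of $x_1^2,x_2^2,x_3^2$, and put $\Delta=\disc(T^3-e_1T^2+e_2T-e_3)$. We apply Lemma~\ref{lem:pencil}.

In the first case $Q/H=\PP(1,2,3)$ and $D=\{e_1e_3\Delta=0\}$. In the second case $Q/H=\PP^2/\mumu_3$ and $D=\{e_1e_3=0\}$. In both cases take the pencil $e_2/e_1^2$. Only the branch $e_1=0$ passes through its base points, and a general member meets $D$ in three, respectively two, other points.

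In the third case $Q/H=\PP(1,3,4)$ with coordinates $z$, $x_1x_2x_3$, $e_2$, and $D=\{\Delta=0\}$. Take the pencil $x_1x_2x_3/z^3$. Since $\Delta=-4e_2^3+\cdots$, the curve $D$ misses the base point and meets a general member three times.
\end{proof}

\section{The quotient $\PP^3/\Alt_7$}\label{sect:A7}

\begin{theorem}\label{thm:A7}
The variety $X=\PP^3/\Alt_7$ is rational.
\end{theorem}

\subsection{The root system $E_8$}\label{ss:E8}
Put $\zeta=e^{2\pi i/7}$ and $\theta=\zeta+\zeta^2+\zeta^4=\frac12(-1+\sqrt{-7})$. The lattice $E_8$ is a Hermitian lattice of rank $4$ over $\ZZ[\theta]$ with unitary group $G=\tilde\Alt_7$, see \cite{Atlas}. Thus $G$ lies in the Weyl group $W$, and $E_8\otimes\CC=V\oplus\bar V$, where the isotropic subspace $V$ is our four-dimensional representation.

We use coordinates $x_\infty,x_0,\dots,x_6$ in which the roots are $\pm x_i\pm x_j$ and $\frac12\sum\pm x_i$, the latter with an even number of minus signs. Every element of order $7$ in $W$ is conjugate to the shift $j\mapsto j+1$. The two isotropic lines in the fixed plane of the shift are interchanged by the reflection in $\frac12\sum x_i$. So we may assume that $V$ is given by
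\begin{equation}\label{eq:V}
x_\infty=\sqrt{-7}\,t_0,\qquad x_j=t_0+\xi_j,\qquad \xi_j=\zeta^jt_1+\zeta^{2j}t_2+\zeta^{4j}t_4 .
\end{equation}
By Theorem~\ref{thm:Bli}, $\Alt_7$ is a maximal finite subgroup of $\PGL(V)$. Hence the stabilizer of $V$ in $W$ acts on $\PP(V)$ as $\Alt_7$, and the finite morphism
\begin{equation}\label{eq:fin}
X\longrightarrow\PP(E_8\otimes\CC)/W
\end{equation}
is birational onto its image.

Let $F$ be the group of order $21$ generated by the shift and by $g\colon j\mapsto2j$. It preserves $V$ and fixes the point $P=(1:0:0:0)$. The element $g$ has eigenvalues $1,1,\omega,\omega^2$ on $V$, so in $\Alt_7$ it is a product of two $3$-cycles. It fixes the line $\ell=\{t_1=t_2=t_4\}$ pointwise.

The ring $\CC[t_1,t_2,t_4]^F$ is a complete intersection, see \cite{WR}. Its generators are
\[
I_3=t_1t_2t_4,\quad I_4=\textstyle\sum t_1^3t_4,\quad I_5=\sum t_1^3t_2^2,\quad I_6=\sum t_1^5t_2,\quad I_7=\sum t_1^7,
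\]
where the sums are over the cyclic permutations of $(t_1,t_2,t_4)$. The relations are
\begin{equation}\label{eq:rel}
I_4I_6-I_3I_7-I_5^2=-I_3^2I_4,\qquad I_6^2-I_5I_7=5I_3I_4I_5-I_4^3-3I_3^2I_6-9I_3^4 .
\end{equation}
We work in the chart $t_0=1$ and denote by $\mm$ the maximal ideal of the local ring of $\CC^3/F$ at $P$. The power sums $p_i=\sum_j\xi_j^i$ satisfy $p_1=p_2=0$, $p_3=42I_3$ and $p_4=28I_4$. Moreover, $p_3,\dots,p_7$ are non-zero multiples of $I_3,\dots,I_7$ modulo $\mm^2$.

Let $z_n\in R_n$ be the sum of $(\alpha/\theta)^{2n}$ over the $120$ pairs of roots $\pm\alpha$. We use this notation only for $n=4,6,7,9,10$.

\begin{slemma}\label{lem:Taylor}
The following assertions hold.
\begin{enumerate}
\item None of $z_4$, $z_6$, $z_7$, $z_9$ vanishes at $P$.
\item The functions $z_4z_{10}/z_7^2$ and $z_4^2z_6/z_7^2$, minus their values at $P$, span a space with a basis $y=I_3+\cdots$, $y'=I_4+\cdots$, where the dots stand for terms of higher order.
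\item The stabilizer of $P$ in $\Alt_7$ is $F$. The normalizer $N$ of $\langle g\rangle$ acts on $\ell$ through a group of order $6$, and the $N$-orbit of $P$ has six points.
\end{enumerate}
\end{slemma}

\begin{proof}
Put $\xi_J=\sum_{j\in J}\xi_j$. Up to sign, the functions $\alpha/\theta$ are $\sqrt{-7}$, the differences $(\xi_i-\xi_j)/\theta$, and the functions $c+\xi_J/\theta$ with
\[
|J|=1,\ c\in\{-2,-\theta^2,-\bar\theta^2\};\qquad |J|=2,\ c\in\{\theta,\bar\theta\};\qquad |J|=3,\ c=1 .
\]
For $|J|=1,2,3$ the sum $\sum_J\xi_J^i$ vanishes if $i=1,2$. It equals $p_3,\,3p_3,\,2p_3$ if $i=3$, and $p_4,\,-p_4,\,-8p_4$ if $i=4$. Put $L_i=\theta^i+\bar\theta^i$, so that $L_0=2$, $L_1=-1$ and $L_i=-L_{i-1}-2L_{i-2}$. Up to terms of order at least $5$ we get $z_n=a_n+b_np_3/\theta^3+c_np_4/\theta^4$, where
\begin{align*}
a_n&=(-7)^n+7\,(5+3L_{2n}+4^n+L_{4n}),\\
b_n&=\textstyle\binom{2n}3(2+3L_{2n-3}-2^{2n-3}-L_{4n-6}),\\
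c_n&=\textstyle\binom{2n}4(-8-L_{2n-4}+2^{2n-4}+L_{4n-8}).
\end{align*}
The values are given in Table~\ref{tab:Taylor}, and (i) follows. Divide the two functions in (ii) by their values at $P$. Then their coefficients of $p_3/\theta^3$ and $p_4/\theta^4$ are
\[
\textstyle\left(-\frac{12787}{4767},\ \frac{11009}{1589}\right)\qquad\text{and}\qquad\left(-\frac{65}{21},\ \frac{55}{7}\right).
\]
These vectors are not proportional, which proves (ii).

An involution of $\Alt_7$ acts on $V$ with eigenvalues $\pm i$, so $z_7$ vanishes at its fixed points. Hence the stabilizer of $P$ has odd order and equals $F$. Since $|N|=18$ and $N\cap F=\langle g\rangle$, we obtain (iii).
\end{proof}

\subsection{Equations}
The group $G$ is perfect, so $R=\bigoplus R_n$ is factorial. Since $h(n)=0$ for $n=1,2,3,5$, the elements $z_4,z_6,z_7,z_9$ are prime. By Lemma~\ref{lem:Taylor}(ii), $z_4z_6$ and $z_{10}$ form a basis of $R_{10}$. Complete $z_4^3,z_6^2$ to a basis of $R_{12}$ by an element $z_{12}$, and complete $z_4^2z_7,z_6z_9$ to a basis of $R_{15}$ by an element $z_{15}$.

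The basic invariants of $W$ have degrees $2,8,12,14,18,20,24,30$. Hence their restrictions to $V$ lie in the ring
\[
R'=\CC[z_4,z_6,z_7,z_9,z_{10},z_{12},z_{15}].
\]
By \eqref{eq:fin}, the morphism $X\to\bar X=\operatorname{Proj}R'$ is finite and birational.

Write $R'$ as a quotient of the polynomial ring in variables $Z_n$ of degree $n$. There are $6$, $10$ and $13$ monomials of degrees $19$, $22$ and $24$, whereas $h$ takes the values $5$, $9$ and $12$. So there exist non-zero relations $F_{19}$, $F_{22}$, $F_{24}$ of these degrees.

\begin{sclaim}\label{cl:19}
The relation $F_{19}$ contains the monomial $Z_4Z_{15}$, and it is irreducible modulo $Z_4$.
\end{sclaim}

\begin{proof}
Without this monomial the relation reads $z_7b=z_9b'$ with non-zero $b\in R_{12}$ and $b'\in R_{10}$. Then $z_7$ divides $b'$, which contradicts $R_3=0$.

Modulo $Z_4$ we have $F_{19}=Z_7(\alpha Z_{12}+\beta Z_6^2)+\gamma Z_9Z_{10}$. This is non-zero, because there is no relation of degree $15$. If it were reducible, then the prime $z_4$ would divide $z_7$, $z_9$, $z_{10}$, or a non-trivial combination of $z_{12}$ and $z_6^2$. This contradicts the choice of the generators.
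\end{proof}

The open set $\{z_4z_7\ne0\}\subset\bar X$ is affine. Its coordinate ring is generated by the functions
\[
\frac{z_4z_{10}}{z_7^2},\quad\frac{z_4^2z_6}{z_7^2},\quad\frac{z_4^3z_9}{z_7^3},\quad\frac{z_4^4z_{12}}{z_7^4},\quad\frac{z_4^7}{z_7^4},\quad\frac{z_4^5z_{15}}{z_7^5}
\]
and the inverse of the fifth one. Give these six functions the weights $2,2,3,4,4,5$. Inspecting the monomials, we see that
\[
Z_4^4F_{19}/Z_7^5,\qquad Z_4^5F_{22}/Z_7^6,\qquad Z_4^8F_{24}/Z_7^8
\]
are polynomials in them of weights at most $5$, $6$ and $8$. By Claim~\ref{cl:19}, the first relation eliminates the last function.

Replace the first two functions by $y,y'$. Let $r,u,u'$ be the next three, minus their values at $P$. Our open set is now an open subset of a threefold $U\subset\mathbb A^5$ with coordinates $y,y',r,u,u'$ of weights $2,2,3,4,4$. The other two relations give polynomials $\Phi_6$ and $\Phi_8$ of weights at most $6$ and $8$ that vanish on $U$.

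\begin{sclaim}\label{cl:sing}
Every polynomial vanishing on $U$ is singular at the origin.
\end{sclaim}

\begin{proof}
An element of $W$ that fixes the point $P$ multiplies the corresponding vector by $\pm1$, because $z_4(P)z_7(P)\ne0$. The only roots vanishing at $P$ are $x_i-x_j$. So the stabilizer of $P$ in $W$ is $\pm\Sym_7$. Hence $p_3,\dots,p_7$ come from the completed local ring of $\PP(E_8\otimes\CC)/W$, and therefore from that of $U$. Thus the five coordinates span the five-dimensional space $\mm/\mm^2$, and so they form a basis of it.
\end{proof}

\begin{sclaim}\label{cl:coprime}
The threefold $U$ is an irreducible component of $\{\Phi_6=\Phi_8=0\}$.
\end{sclaim}

\begin{proof}
First we show that no non-zero polynomial of weight at most $5$ vanishes on $U$. By Claim~\ref{cl:sing}, it would have the form $q(y,y')+r\,l(y,y')$, with $q$ quadratic and $l$ linear. Here $l\ne0$, because $y'/y$ is not constant. The initial forms $I_3$ and $I_4$ of $y$ and $y'$ are coprime, so $l$ divides $q$. This gives a linear relation, which contradicts Claim~\ref{cl:sing}.

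Next, $R'$ has no relation of degree $18$. Such a relation is a combination of
\[
Z_9^2,\quad Z_6Z_{12},\quad Z_4^2Z_{10},\quad Z_4Z_7^2,\quad Z_4^3Z_6,\quad Z_6^3 .
\]
It does not involve $Z_{15}$, so it is singular at $P$ by Claim~\ref{cl:sing}. Differentiate it with respect to $Z_9,Z_{12},Z_{10},Z_7,Z_4,Z_6$ in turn. By Lemma~\ref{lem:Taylor}(i), all six coefficients vanish.

Hence $F_{22}$ is non-zero modulo $Z_4$. It is not divisible by $F_{19}$ modulo $Z_4$, since there are no monomials of degree $3$. By Claim~\ref{cl:19}, $Z_4,F_{19},F_{22}$ is a regular sequence. In particular $\Phi_6\ne0$, and so $\Phi_6$ is irreducible of weight $6$ by the first step.

Suppose that $\Phi_6$ divides $\Phi_8$. Then $Z_4^iF_{24}\in(F_{19},F_{22})$ for some $i$, hence $F_{24}\in(F_{19},F_{22})$. This is impossible, since there are no monomials of degree $5$ or $2$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:A7}}]
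Put $\lambda=y'/y$, and substitute $y'=\lambda y$, $r=y\rho$, $u=yv$, $u'=yv'$. By Claim~\ref{cl:sing}, both equations become divisible by $y^2$. Listing the monomials of weights at most $6$ and $8$, we find
\[
\Phi_6/y^2=a\rho^2+(\text{degree}\le1),\qquad \Phi_8/y^2=b\,y\rho^2+(\text{degree}\le2).
\]
Here $a,b\in\Bbbk$, and the degrees are taken in $y,\rho,v,v'$. If $a\ne0$, use the first equation to remove $y\rho^2$ from the second. Thus $\CC(X)=\Bbbk(Z)$, where $Z\subset\PP^4_\Bbbk$ is a component of the intersection of two quadrics, or of a hyperplane and a cubic.

It remains to find a singular $\Bbbk$-point. The function $\lambda$ is the ratio of the invariant forms $z_7^2y'$ and $z_7^2y$ of degree $28$. On $\ell$ these forms vanish to orders $4$ and $3$ at each of the six points of the $N$-orbit of $P$. So $\lambda|_\ell$ is non-constant and has degree at most $28-18=10$. Its degree is divisible by $6$. Hence $\lambda$ has degree one on $\ell/N$, and therefore also on the image $C\subset\bar X$ of $\ell$.

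The threefold $X$ has singularities of type $A_2$ along the image of $\ell$. Since $X$ is the normalization of $\bar X$, the latter is singular along $C$. The generic point of $C$ lies in $\{z_4z_7y\ne0\}$, so it is a singular $\Bbbk$-point of $Z$. Apply Lemma~\ref{lem:quartic}.
\end{proof}

\section{The quotients $\PP^3/\Alt_6$ and $\PP^3/\Sym_6$}\label{sect:A6}

\begin{theorem}\label{thm:A6}
The varieties $\PP^3/\Alt_6$ and $\PP^3/\Sym_6$ are rational.
\end{theorem}

We restrict $V$ to $G=\tilde\Alt_6$, chosen so that $g=(123)(456)$. Then $N\subset\Alt_6$. Now $h(1)=h(2)=h(3)=0$ and $h(4)=2$. So the invariant octics $w,w'$ span a pencil without fixed components. Put $\lambda=w'/w$.

Each of the $20$ subgroups generated by a $3$-cycle fixes two lines pointwise. Let $\Gamma$ be the union of these $40$ lines. A Klein four-group has no fixed points in $\PP^3$, because its preimage in $G$ is a quaternion group. Two non-commuting $3$-cycles generate a group containing a Klein four-group, so they have no common fixed point. The group generated by two disjoint $3$-cycles has four distinct characters on $V$.

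Under each of the six point stabilizers $\tilde\Alt_5\subset G$, the space $V$ splits as $V_2\oplus V_2'$, the sum of the two representations of dimension $2$. Let $\Lambda$ be the union of the resulting $12$ lines. They are pairwise disjoint, since any two of them are invariant under a common subgroup $\Alt_4$.

\begin{lemma}\label{lem:base}
The base curve of the pencil is $\Gamma+2\Lambda$. Its general member is smooth along $\Lambda$. The function $\lambda$ has degree one on $\ell/N$.
\end{lemma}

\begin{proof}
A $3$-cycle acts by $\omega^{\pm1}$ on the plane in $V$ over a line of $\Gamma$. Hence every invariant of degree prime to $3$ vanishes on $\Gamma$.

The group $\tilde\Alt_5$ has no binary invariants of degree $8$, so the octics vanish on $\Lambda$. The normal derivative of an octic along $\PP(V_2)$ lies in $(\mathrm S^7V_2\otimes V_2')^{\tilde\Alt_5}$, which is one-dimensional. Thus some member of the pencil is singular along this line, and the line has multiplicity at least $2$ in the base curve. The same holds for $\PP(V_2')$. As $40+24=64$, the base curve is $\Gamma+2\Lambda$.

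In particular, the normal derivative of a general member along a line of $\Lambda$ is non-zero. Its zeros form an $\Alt_5$-invariant set of at most $7$ points on this line, so there are none.

The element $g$ permutes the lines of $\Lambda$ freely, so $\ell\cap\Lambda=\varnothing$. A point of $\ell\cap\Gamma$ is fixed by a $3$-cycle commuting with $g$. It is therefore one of the two points of $\ell$ fixed by $\langle(123),(456)\rangle$. At such a point, $\ell$ and the two branches of $\Gamma$ are the three coordinate axes. The base scheme is reduced there, being a generically reduced complete intersection. So the restriction of the pencil to $\ell$ has exactly two simple base points, and $\lambda|_\ell$ has degree $6$. Now use Lemma~\ref{lem:Taylor}(iii).
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:A6}}]
Let $S=\{w'=\lambda w\}\subset\PP^3_\Bbbk$. This is a normal surface with $K_S=\OOO_S(4)$. Let $\Sigma$ be the minimal resolution of $S/\Alt_6$. By Lemma~\ref{lem:base}, the line $\ell$ gives a $\Bbbk$-point of type $A_2$ on $S/\Alt_6$, away from the base curve. Let $\Theta$ be its exceptional curve. Let $D$ consist of the image of $\Lambda$ and all other exceptional curves. The lines of $\Lambda$ are disjoint and have self-intersection $-6$ on $S$, so $D$ is negative definite.

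For $f\in R_{10}$, the fraction $f/w^3$ has degree $-4$. It is therefore an invariant rational section of $-K_S$, regular outside $\Gamma\cup\Lambda$. Along $\Gamma$ the form $w$ has a simple zero and $f$ vanishes, so the pole has order at most $2$. The map $S\to S/\Alt_6$ has ramification index $3$ along $\Gamma$. Hence $f/w^3$ descends to a section of $-K_\Sigma$ on $\Sigma\setminus D$. These sections span a space of dimension $h(10)-h(6)=5$. By Proposition~\ref{prop:crit}, $\PP^3/\Alt_6$ is rational.

We claim that $\Sym_6$ acts non-trivially on the pencil. Otherwise $\lambda|_\ell$ is invariant under the normalizer $\Sym_3\times\Sym_3$ of $\langle g\rangle$ in $\Sym_6$. Since $\lambda|_\ell$ has degree $6$, the factor $\Sym_3$ containing $g$ then fixes $\ell$ pointwise. An involution in this factor interchanges the other two eigenvectors of $g$, so it is a reflection. This is impossible, because $\Sym_6$ preserves the $G$-invariant symplectic form on $V$ up to a scalar.

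Thus $\Sym_6/\Alt_6$ acts on $\Bbbk$ with a fixed field $\Bbbk_0$ of index $2$. The triple $(\Sigma,D,\Theta)$ descends to $\Bbbk_0$, and the descended surface has function field $\CC(\PP^3/\Sym_6)$. The assumptions of Proposition~\ref{prop:crit} can be checked over $\Bbbk$, so this field is rational too.
\end{proof}

\section{The quotient $\PP^3/\PSL_2(\bF_7)$}\label{sect:L27}

\begin{theorem}\label{thm:L27}
The variety $X=\PP^3/\PSL_2(\bF_7)$ is rational.
\end{theorem}

\subsection{The pencil}
In Klein's model, $G=\SL_2(\bF_7)$ permutes the eight forms \eqref{eq:V} up to sign, see \cite{Edge}. The point $P$ has stabilizer $F$. Its orbit is the base scheme of the invariant net
\[
Q_1=2t_0t_1-t_4^2,\qquad Q_2=2t_0t_2-t_1^2,\qquad Q_4=2t_0t_4-t_2^2 .
\]
The invariant quartic curve in the plane of this net is Klein's quartic $I_4=0$. The orbits on it have lengths $24$, $56$, $84$ and $168$, and the $24$ points are its flexes. We have the invariants
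\begin{gather*}
z_2=\tfrac1{28}\textstyle\sum x_i^4=2t_0^4+6t_0I_3+I_4,\\
y=t_0x_0\cdots x_6-\tfrac14z_2^2=8I_3+\cdots,\qquad y'=I_4(Q_1,Q_2,Q_4)=16I_4+\cdots .
\end{gather*}
Put $\lambda=y'/y$. The line $\ell$ contains two points of the orbit of $P$, which are interchanged by an involution normalizing $\langle g\rangle$. At each of them $y|_\ell$ and $y'|_\ell$ vanish to orders $3$ and $4$. So $\lambda$ has degree $2$ on $\ell$, and degree one on its image in $X$.

Let $X'\to X$ be the blowup of $\mm$. By \eqref{eq:rel} it is crepant, its exceptional divisor is the integral quartic surface
\[
E=\{I_4I_6-I_3I_7-I_5^2=I_6^2-I_5I_7=0\}\subset\PP^4,
\]
and $\dim\OOO_{X,P}/\mm^3=1+5+13=19$. Let $\Sigma'\subset X'$ be the generic member of the proper transform of the pencil. On $E$ the equation $I_7=0$ forces $I_5=I_6=0$, and then $y=y'=0$ forces $I_3=I_4=0$. So $I_7\ne0$ at every base point of the pencil on $E$. In particular, there are only finitely many such points.

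\begin{sclaim}\label{cl:neg}
Every base curve $C\subset X'$ of the pencil satisfies $\Sigma'\cdot C<0$.
\end{sclaim}

\begin{proof}
The curve $C$ is the image of a $G$-irreducible component $\tilde C$ of the curve $\{y=y'=0\}\subset\PP^3$. The latter has degree $64$ and multiplicity $12$ at $P$. Its tangents at $P$ are the three coordinate axes. So $\tilde C$ has multiplicity $3e$ at $P$, with $e\le4$. Let $d=\deg\tilde C$.

Along each branch of $\tilde C$ at $P$, the ideal $\mm$ is generated by $I_7$. Hence the orders of $\mm$ along these branches add up to at least $21e$. The pencil consists of octics and the orbit of $P$ has eight points, so it is enough to prove that $d<21e$.

The net maps $\tilde C$ to Klein's quartic with some degree $\delta$, and $2d-24e=4\delta$. If $\delta=0$, then $d\le48$, so $\tilde C$ lies over the flexes. But the fiber over the flex $(1:0:0)$ is the irreducible quartic $(1:2s:2s^2:2s^4)$, which gives $d\ge96$. Thus $\delta>0$.

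The Hessian of Klein's quartic therefore pulls back to an invariant of degree $12$ that lies in $\mm$ and does not vanish on $\tilde C$. Hence $12d\ge8\cdot21e$, that is, $d\ge14e$. The numbers $d-14e$ of all the components, counted with multiplicities, add up to $64-56=8$. So $d\le14e+8$. As $d$ is even, the inequality $d<21e$ can fail only if $e=0$ and $d\le8$, or $e=1$ and $d=22$. In both cases $\delta\le5$. Then $\tilde C$ is irreducible, since $G$ has no proper subgroup of index less than $7$.

If $e=0$, the Hurwitz formula shows that $\tilde C$ has genus at least $2\delta+1=d+1$. This curve spans $\PP^3$. By Castelnuovo's bound, $d=8$ and $\tilde C$ lies on a unique quadric. This contradicts $h(1)=0$.

If $d=22$, then $z_2$ cuts out an invariant divisor of degree $88$ on the normalization of $\tilde C$, because $z_2(P)\ne0$. The orbits on this curve have lengths $24$, $56$, $84$ or $168$, and $88$ is not a sum of such numbers.
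\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:L27}}]
Let $\Sigma$ be the minimal resolution of the normalization of $\Sigma'$. The line $\ell$ gives a $\Bbbk$-point of type $A_2$ on $\Sigma'$, away from the base locus. Let $\Theta$ be its exceptional curve. Let $D$ consist of the preimage of the base locus and all other exceptional curves. Another member of the pencil cuts out on $\Sigma'$ an effective divisor whose support is the base locus. By Claim~\ref{cl:neg}, this divisor is negative on each of its components. Hence $D$ is negative definite.

The action on $\PP^3$ is free in codimension one. So for $f\in R_{4m+2}\cap\mm^m$ the fraction $f/y^m$ is a section of $-K_{X'}$, regular outside the proper transform of $\{y=0\}$. By adjunction it gives a section of $-K_\Sigma$ on $\Sigma\setminus D$.

Put $d_m=\dim(R_{4m+2}\cap\mm^m)$. The order of vanishing along $E$ is the $\mm$-adic valuation, and $y'-\lambda y$ has order one. Hence the above sections span a $\Bbbk$-space of dimension $d_m-d_{m-1}$. These spaces increase with $m$. We have $d_1=h(6)-1=4$ and $d_3\ge h(14)-19=13$. Therefore $2(d_3-d_2)\ge d_3-d_1\ge9$, and $d_3-d_2\ge5$. Apply Proposition~\ref{prop:crit}.
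\end{proof}

\section{Quotients of the Segre cubic}\label{sect:Segre}

Let $\mathcal S=\{\sum x_i=\sum x_i^3=0\}\subset\PP^5$, with $\Sym_6$ permuting the coordinates.

\begin{theorem}\label{thm:S6}
The variety $\mathcal S/\Alt_6$ is rational.
\end{theorem}

\begin{proof}
The polynomial $f=\prod(T-x_i)$ has no terms $T^5$ and $T^3$. So in general it can be written uniquely as
\[
f=(T^2-s)^3+\tau\,(3T^2+12tT-s-2n),\qquad \tau=w-(s-n)^2,
\]
where $t,s,n,w$ have weights $1,2,2,4$. As $\tau\to0$, the roots form two triples of size $O(\tau^{1/3})$. Hence $\disc f=\tau^4\Phi$, where $\Phi$ is a polynomial of weight $14$.

For $t=0$ the polynomial $f$ is a cubic in $T^2$ with discriminant $-108\tau^2w$. So $\Phi|_{t=0}$ is divisible by $w^2$. It follows that $\Phi$ has total degree at most $6$ in $s,n,w$. Setting $t=1$, we get
\[
\CC(\mathcal S/\Alt_6)=\CC(s,n,w)\big(\sqrt\Phi\big).
\]
Consider the following two curves in $(s,n,w)$-space:
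\begin{align*}
C_3\colon&\quad\big(2u^3+5u^2,\ \ 3u^2+10u,\ \ -36u^4-40u^3+100u^2\big),\\
C_2\colon&\quad\tfrac{v}{v+2}\big(2v(3v+5),\ \ 9v^2+31v+30,\ \ 9v(12v^2+45v+50)\big).
\end{align*}
On $C_3$ the polynomial $f$ has the triple root $u$. On $C_2$ we have
\[
f=(T^2-3vT+q)^2(T^2+6vT+9v^2+q),\qquad q=2v^2/(v+2).
\]
Since $\tau$ vanishes on neither curve, $\Phi$ is singular along both. Put
\[
q_1=w+4n^2-100s,\qquad q_2=w(n+5)+27s^2-10ns-5n^2 .
\]
Both quadrics vanish on the quartic curve $C_3$, so $C_3$ is their complete intersection. On $C_2$, substitution gives
\[
q_1=\frac{v^2(2v+5)^2(9v+10)^2}{(v+2)^2},\qquad q_2=3v\,q_1 .
\]
Put $\lambda=q_2/q_1$. The quadric $Z_0=\{q_2=\lambda q_1\}\subset\PP^3_\Bbbk$ is smooth. The sextic form defined by $\Phi$ vanishes doubly along $C_3$, so $\Phi|_{Z_0}=q_1^2\Psi$ for a quadratic form $\Psi$. Thus our field is the function field of the double cover $y^2=\Psi$ of $Z_0$, which is an intersection of two quadrics in $\PP^4_\Bbbk$. The point $v=\lambda/3$ of $C_2$ gives a singular $\Bbbk$-point on it. Apply Lemma~\ref{lem:quartic}.
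\end{proof}

\begin{theorem}\label{thm:S5}
Let $\Alt_5\subset\Alt_6$ be the stabilizer of $x_6$. Then $\mathcal S/\Alt_5$ is rational.
\end{theorem}

\begin{proof}
Let $e_i$ be the elementary symmetric functions of $x_1,\dots,x_5$. The equation of $\mathcal S$ is $e_3=e_1e_2$. Set $e_1=1$. Then in general
\[
f=\prod_{i\le5}(T-x_i)=(T-1)(T^2-s)^2+w\,(T-1+\lambda),
\]
and $\CC(\mathcal S/\Sym_5)=\Bbbk(s,w)$. Give $s$ and $w$ the weights $1$ and $2$. Then $\disc f$ has weight at most $10$ and is divisible by $w^2$. Hence $\CC(\mathcal S/\Alt_5)=\Bbbk(s,w)(\sqrt\Phi)$, where $\Phi=w^{-2}\disc f$ has weight at most $6$.

The polynomial $f$ equals $(T^2-(1-v)T-v^2)^2(T-2v+1)$ on the curve
\[
C_2\colon\quad \lambda=\frac{8v^2}{5v-1},\qquad s=\frac{5v^2-4v+1}2,\qquad w=\frac{(1-v)^3(5v-1)}4 .
\]
It has the triple root $u$ on the curve
\[
C_3\colon\quad \lambda=\frac{2(1-u)(1-3u)}{2-5u},\qquad s=\frac{u^2(3-5u)}{1-3u},\qquad w=-\frac{4u^3(1-u)^2(2-5u)}{(1-3u)^2}.
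\]
The function $\lambda$ has degree $2$ on both curves. So $C_2$ gives two conjugate singular points of the plane curve $\Phi=0$ over $\Bbbk$. They have different $s$-coordinates, because $\CC(\lambda,s)=\CC(v)$.

Over a general point of $C_3$ the cubic $\mathcal S$ is smooth, and the stabilizer $\Sym_3$ acts on it as a reflection group. Hence $C_3$ gives two ordinary cusps of $\Phi=0$. The projections of $C_2$ and $C_3$ to the $(\lambda,s)$-plane are different, as one sees at $u=1/3$, where $\lambda=0$ and $s=\infty$. Therefore the $s$-coordinates of the cusps differ from those of the first two points.

Let the first two points be given by $m(s)=w-l(s)=0$, with $m$ quadratic and $l$ linear over $\Bbbk$. Put $\mu=(w-l)/m$. Since $\Phi$ is singular at these points,
\[
\Psi:=\Phi/m^2=c\,m\mu^3+\alpha\mu^2+\beta\mu+\gamma,
\]
where $c\in\Bbbk$ and $\alpha,\beta,\gamma\in\Bbbk[s]$ have degree at most $2$. So $y^2=\Psi$ is a conic bundle over the $\mu$-line. Its discriminant $\disc_s\Psi$ has degree at most $6$ in $\mu$.

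The line $\mu=\mu_i$ through a cusp is not a component of $\Psi=0$. It therefore meets this curve with multiplicity exactly $2$ at the cusp, and nowhere else. Hence $\mu_1\ne\mu_2$, and both are triple roots of $\disc_s\Psi$. Thus only the fibers over $\mu_1$, $\mu_2$ and $\infty$ can degenerate. Apply Theorem~\ref{thm:Isk}.
\end{proof}

\section{The Mukai--Umemura threefold}\label{sect:MU}

Let $M_{12}$ be the space of binary forms of degree $12$, and let $f\in M_{12}$ be an icosahedral form. The closure $X^{\mathrm{mu}}$ of the $\SL_2$-orbit of $(1,f)$ in $\PP(\CC\oplus M_{12})$ is a smooth anticanonically embedded Fano threefold \cite{MU}. Its Picard group is generated by the canonical class, its degree is $22$, and its third Betti number is zero. The open orbit is $\PGL_2/\Alt_5$. Hence $\PP^3/(\Sym_4\times\Alt_5)$ is birational to $X^{\mathrm{mu}}/\Sym_4$, see \cite[\S2]{P10}.

\begin{theorem}\label{thm:MU}
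The variety $X^{\mathrm{mu}}/\Sym_4$ is rational.
\end{theorem}

The octahedral group $\Sym_4$ has no fixed point in the open orbit, but it has an orbit of length two. Indeed, put $\kappa=22/\sqrt5$. Then the icosahedral forms
\[
f_\pm=\kappa\,a^2b^2(a^4-b^4)^2\pm(a^{12}-33a^8b^4-33a^4b^8+b^{12})
\]
are fixed by $\Alt_4$ and interchanged by $\Sym_4$. Let $Y$ be the blowup of the two points $(1,f_\pm)$, with exceptional divisor $E=E_++E_-$.

\begin{lemma}\label{lem:nef}
The divisor $-K_Y$ is nef, and $(-K_Y)^3=6$.
\end{lemma}

\begin{proof}
We first show that no hyperplane section has a triple point at $(1,f_+)$ and a double point at $(1,f_-)$. Put $\mathfrak g=\mathfrak{sl}_2$. We must check that $(1,f_\pm)$, $\mathfrak gf_\pm$ and $\mathfrak g^2f_+$ span $\CC\oplus M_{12}$.

As an $\Alt_4$-module, $\CC\oplus M_{12}$ is the sum of three trivial characters, the two non-trivial characters, and three copies of the three-dimensional representation. Our span is a submodule. The Casimir operator shows that it contains $f_+$, hence also $\CC$ and $f_-$.

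Next consider the forms
\[
(a\partial_a-b\partial_b)f_\pm\qquad\text{and}\qquad(a^2\partial_b^2-b^2\partial_a^2)f_+ .
\]
They transform by the same non-trivial character of the Klein four-group. Their coefficients of $a^{12}$, $a^{10}b^2$, $a^8b^4$ are $(\pm12,8\kappa,\mp132)$ and $(2\kappa,-528,-150\kappa)$. These three vectors are independent, so the span contains all three copies of the three-dimensional representation. Finally, the last form generates a five-dimensional irreducible $\Alt_5$-module in $\mathfrak g^2f_+$, and this module contains both non-trivial characters of $\Alt_4$.

Thus the restriction $H^0(Y,-K_Y)\to H^0(E_+,\OOO(2))$ is injective. It is bijective, since $h^0(-K_Y)\ge14-8=6$. By symmetry, the base locus of $|-K_Y|$ is disjoint from $E$. A curve disjoint from $E$ has positive anticanonical degree, so $-K_Y$ is nef. Its cube is $22-16=6$.
\end{proof}

\begin{proposition}\label{prop:link}
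Possibly after an $\Sym_4$-equivariant flop, $Y$ becomes an equivariant conic bundle over $\PP^2$ whose discriminant has degree $2$.
\end{proposition}

\begin{proof}
We follow Takeuchi's method \cite{Tak}. We use Mori's classification of extremal contractions \cite{Mori} in its equivariant form \cite{P21}, and the properties of flops from \cite{Kol}.

An invariant divisor class has the form $D=-xK_Y-yE$ with $x,y\in\ZZ$. Put $m=3x-4y$ and $q=-K_Y\cdot D^2$. From $K_Y^2\cdot E=8$ and $-K_Y\cdot E^2=-4$ we get
\begin{equation}\label{eq:Pell}
K_Y^2\cdot D=2m,\qquad m^2-22y^2=\tfrac32\,q .
\end{equation}
The invariant Mori cone of $Y$ has two extremal rays, and one of them gives $Y\to X^{\mathrm{mu}}$.

Suppose that the other ray is $K$-trivial and contracts a reduced divisor $D$. Then $m=0$, so $3$ divides $y$, and $q\ne0$. Hence $D$ is contracted to a curve of Du Val singularities. An end component $C$ of a general fiber has $D\cdot C\in\{-1,-2\}$. But $D\cdot C=-yE\cdot C$ is divisible by $3$, a contradiction.

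So the second ray is $K$-negative or flopping. Let $Y^+$ be $Y$ in the first case and the flop of $Y$ in the second. Then $Y^+$ is smooth with $b_3=0$, and \eqref{eq:Pell} holds on it. Let $\varphi$ be the remaining invariant extremal contraction of $Y^+$. It is $K$-negative.

Suppose that $\varphi$ is birational. Its exceptional divisor $D$ has $c\le2$ components, and they are disjoint. Each is contracted to a point or to a smooth rational curve, so $q=-2c$ and $m^2-22y^2=-3c$. The value $c=1$ is impossible modulo $11$.

Let $c=2$. If the components are contracted to points, then $m\le4$. If they are contracted to curves, then the image is a smooth Fano threefold of degree $6+4m+q\le64$, so $m\le15$. The only solution with $0<m\le15$ and $x\in\ZZ$ is $(x,y)=(0,-1)$, that is, $D=E$. But $E$ is negative on the other ray of $Y^+$, and an effective divisor cannot be negative on both rays.

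If $\varphi$ maps onto a curve, then a fiber has $q=0$, which contradicts \eqref{eq:Pell}. So $\varphi$ is a conic bundle over a smooth rational surface of Picard number at most $2$ and invariant Picard number $1$. This surface is $\PP^2$ or $\PP^1\times\PP^1$. In the second case the pullback of $\OOO(1,1)$ has $q=4$, which is impossible modulo $11$. In the first case the pullback of a line has $q=2$ and $2m=12-\deg\Delta$, where $\Delta$ is the discriminant. From $m^2-22y^2=3$ and $0\le m\le6$ we get $m=5$. Hence $\deg\Delta=2$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:MU}}]
No non-trivial element of $\Sym_4$ fixes a divisor of $Y$ pointwise. Indeed, its fixed locus in the open orbit has dimension at most one, and it acts non-trivially on the boundary divisor and on $E$. An element acting trivially on the base $\PP^2$ would have a fixed point in every fiber. So the action on $\PP^2$ is faithful.

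Since $\Sym_4$ has no faithful two-dimensional representation, this is the action by rotations of the cube. The only invariant curve of degree $2$ is $x_1^2+x_2^2+x_3^2=0$. Thus $Y^+/\Sym_4$ is a rational curve fibration over $\PP^2/\Sym_4=Q/(\Sym_4\times\langle\tau\rangle)$, and Corollary~\ref{cor:oct} applies.
\end{proof}

\begin{sremark}
This also settles the case of $\PP(V_5)/\Alt_5$, left open in \cite{P24}. Regard the five-dimensional irreducible representation $V_5$ as the space of traceless symmetric $3\times3$ matrices. Taking eigenlines identifies $V_5$ birationally with an equivariant vector bundle of rank $2$ over $\PGL_2/\Sym_4$. By the no-name lemma, $\PP(V_5)/\Alt_5$ is birational to $X^{\mathrm{mu}}/\Sym_4\times\PP^1$, so it is rational.
\end{sremark}

\section{Proof of Theorem~\ref{thm:main}}\label{sect:proof}

We use the following known results.

\begin{theorem}\label{thm:known}
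Let $G\subset\PGL_4(\CC)$ be finite. Then $\PP^3/G$ is rational in each of the following cases:
\begin{enumerate}
\item $G$ is reducible \cite[\S1]{P10};
\item $G$ is monomial \cite{HKY}, see also \cite{P10};
\item $G$ is imprimitive and not solvable \cite[\S5]{P24};
\item $G$ is $\Alt_5$ or $\Sym_5$ \cite[\S\S3--5]{P24};
\item $G$ is $\Alt_4\times\Alt_5$ or $\Alt_5\times\Alt_5$ \cite[\S2]{P10};
\item $G$ is the image of a reflection group.
\end{enumerate}
\end{theorem}

Case (vi) follows from the Chevalley--Shephard--Todd theorem. It covers $\operatorname{PSp}_4(\bF_3)$ and $\Alt_5\wr\mumu_2$, which come from the reflection groups $G_{32}$ and $H_4$.

\begin{lemma}\label{lem:imp}
If $G\subset\GL(V)$ is a finite solvable imprimitive group and $\dim V=4$, then $\PP(V)/G$ is rational.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:known}, we may assume that $G$ is irreducible and not monomial. Then $G$ interchanges two planes $V'$ and $V''$. Their stabilizer $G_0$ acts on each of $\PP(V')$ and $\PP(V'')$ as $\Alt_4$ or $\Sym_4$. Let $\bar G_0\subset\bar G$ be the images of $G_0\subset G$ in the automorphism group of $\PP(V')\times\PP(V'')$.

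Suppose first that $\bar G_0$ does not act faithfully on $\PP(V'')$. Then it contains the Klein four-group of the first factor. Taking commutators and conjugating, we see that $G$ contains the product $\mathrm Q_8\times\mathrm Q_8$ of the quaternion subgroups of $\SL(V')$ and $\SL(V'')$ as a normal subgroup.

The invariants of $\mathrm Q_8$ on $V'$ are generated by the two tetrahedral quartics $A,B$ and the octahedral sextic $t$, with $t^2=A^3-B^3$ after scaling. So $\CC(V')^{\mathrm Q_8}=\CC(t/A,\,t/B)$. The normalizer of $\mathrm Q_8$ permutes these two functions up to scalars. Hence $G$ acts by monomial matrices on four generators of $\CC(V)^{\mathrm Q_8\times\mathrm Q_8}$, all homogeneous of degree $2$. Apply Theorem~\ref{thm:known}(ii).

Otherwise we can identify $\PP(V')$ with $\PP(V'')$ so that $\bar G_0$ acts diagonally. The normalizer of $\bar G_0$ is then $\Sym_4\times\langle\tau\rangle$, so $\bar G$ is one of the three groups of Corollary~\ref{cor:oct}. The blowup of $\PP(V)$ along the two lines is a $\PP^1$-bundle over $\PP(V')\times\PP(V'')$. The corollary applies to its quotient by $G$.
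\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:main}}]
We argue by induction on $|G|$. By Theorem~\ref{thm:known} and Lemma~\ref{lem:imp}, we may assume that $G$ is primitive. The groups in Theorem~\ref{thm:Bli}(i) are covered by Theorem~\ref{thm:known}. Those in Theorem~\ref{thm:Bli}(ii) are covered by Theorems~\ref{thm:A7}, \ref{thm:A6}, \ref{thm:L27} and~\ref{thm:MU}.

Let $G=\mumu_2^4.H$. By a theorem of Kolpakov-Miroshnichenko and Prokhorov \cite[\S3]{P10}, $\PP^3/G$ is birational to $\mathcal S/H$, where $H\subset\Sym_6$ acts by permutations.

Suppose that $H$ lies in one of the two classes of maximal subgroups $\Sym_4\times\Sym_2$. Then it preserves a non-trivial isotropic subgroup of $\mumu_2^4$, and $G$ is not primitive.

Suppose that $H$ lies in $\Sym_3\wr\Sym_2$ or in a transitive $\Sym_5$. Then $\mathcal S$ is $H$-equivariantly birational to $\PP^3$, see \cite[\S3]{P10}. In the first case we project from a node. In the second we use the map of $\PP^3$ given by the quadrics through five points. The induction hypothesis applies.

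The remaining subgroups are $\Sym_6$, $\Alt_6$, and the intransitive $\Sym_5$ and $\Alt_5$. We have $\mathcal S/\Sym_6\simeq\PP(2,4,5,6)$ and $\mathcal S/\Sym_5\simeq\PP(1,2,4,5)$. The two alternating groups are covered by Theorems~\ref{thm:S6} and~\ref{thm:S5}.
\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{cor:main}}]
The quotient $V/G$ is birational to $\PP(V)/G\times\PP^1$, which gives the first assertion. Dropping repeated summands from a faithful representation of dimension at most four, we get a faithful subrepresentation of the regular one. The second assertion now follows from the no-name lemma \cite{CTS}.
\end{proof}

\appendix
\section{Tables}

By Molien's formula, $h(n)$ is the coefficient of $T^{2n}$ in the average of $1/\det(1-T\gamma)$ over $\gamma\in G$. Table~\ref{tab:classes} lists these determinants for one lift of each element of the projective group. It gives the following values.
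\begin{itemize}
\item For $\tilde\Alt_7$, the values $h(1),\dots,h(15)$ are $0,0,0,1,0,1,1,1,1,2,1,3,2,3,3$. Moreover, $h(19)=5$, $h(22)=9$ and $h(24)=12$.
\item For $\tilde\Alt_6$, we have $h(1)=h(2)=h(3)=0$, $h(4)=2$, $h(6)=3$ and $h(10)=8$.
\item For $\SL_2(\bF_7)$, we have $h(1)=0$, $h(6)=5$ and $h(14)=32$.
\end{itemize}

\renewcommand{\arraystretch}{1.25}
\begin{table}[h]
\caption{Numbers of elements of each cycle type}\label{tab:classes}
\begin{tabular}{l|l|rrr}
type & $\det(1-T\gamma)$ & $\Alt_7$ & $\Alt_6$ & $\PSL_2(\bF_7)$\\\hline
$1$ & $(1-T)^4$ & 1&1&1\\
$2^2$ & $(1+T^2)^2$ & 105&45&21\\
$3$ & $(1+T+T^2)^2$ & 70&40&0\\
$3^2$ & $(1-T)(1-T^3)$ & 280&40&56\\
$4\cdot2$ & $1+T^4$ & 630&90&42\\
$5$ & $1+T+T^2+T^3+T^4$ & 504&144&0\\
$3\cdot2^2$ & $1-T^2+T^4$ & 210&0&0\\
$7$ & $(1-T)(1-\theta T+\bar\theta T^2-T^3)$ & 360&0&24\\
$7$ & $(1-T)(1-\bar\theta T+\theta T^2-T^3)$ & 360&0&24
\end{tabular}
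\end{table}

\begin{table}[h]
\caption{Taylor coefficients of the invariants $z_n$ of $\tilde\Alt_7$ at $P$}\label{tab:Taylor}
\begin{tabular}{l|rrrrr}
$n$ & $4$ & $6$ & $7$ & $9$ & $10$\\\hline
$a_n$ & $6720$ & $103488$ & $-887040$ & $-35223552$ & $285257280$\\
$b_n/a_n$ & $-1$ & $15/14$ & $13/12$ & & $1539/3178$\\
$c_n/a_n$ & $-1/4$ & $195/56$ & $-39/16$ & & $29279/12712$
\end{tabular}
\end{table}

\end{document}
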